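# Quantum liftings of Frobenius kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a restricted simple Lie algebra over an algebraically closed field of characteristic $p\ge7$, and let $u(\mathfrak g)$ be its restricted enveloping algebra. We prove that $u(\mathfrak g)$ lifts to a Hopf algebra in characteristic zero if and only if $\mathfrak g$ is classical, Hamiltonian, or the Witt algebra with $p=7$. In all other cases it does not lift even as a quasi-Hopf algebra. When $\mathfrak g$ is the Lie algebra of a simply connected simple group, every lift is a twist of Lusztig's small quantum group at a primitive $p$-th root of 1.

## Introduction

Let $G$ be a simple, simply connected algebraic group in characteristic $p$, with Lie algebra $\mathfrak g$. Its Frobenius morphism does not lift to a morphism of groups in characteristic zero. In 1990 Lusztig found that it does lift to a morphism of *quantum* groups. The kernel of Frobenius, whose group algebra is $u(\mathfrak g)$, then lifts to the small quantum group at a $p$-th root of 1 (cf. [Lu-1], [Lu-2]). Further quantum Frobenius morphisms appear in [DKP] and [DL]. Gavarini [Ga] completed the picture for a dual pair of multiparameter Poisson groups, and pointed out that such morphisms are beyond the reach of formal quantization.

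All these constructions start from a quantum group given by generators and relations. This leaves two questions open. Are quantum groups at roots of 1 the only way to lift a Frobenius kernel? And do the non-classical simple Lie algebras of characteristic $p$ have quantum lifts as well?

We answer both questions for restricted simple Lie algebras and $p\ge7$.

> *If $\mathfrak g=\mathrm{Lie}(G)$ is simple, every lift of $u(\mathfrak g)$ to characteristic zero is a twist of the small quantum group at a primitive $p$-th root of 1* (Theorem 4.2).
>
> *For a restricted simple $\mathfrak g$, the Hopf algebra $u(\mathfrak g)$ lifts if and only if $\mathfrak g$ is classical, Hamiltonian, or $W(1)$ with $p=7$* (Theorem 6.3).

The Witt algebra $W(1)$ lifts for $p=5$ too. Its two quantum versions are pointed Hopf algebras of types $B_2$ and $G_2$ with a deformed Serre relation. Such Hopf algebras are known as exceptional cases in the classification of pointed Hopf algebras (cf. [Di], [GJ]). Their connection with the Witt algebra appears to be new.

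Earlier lifting theorems concern commutative finite group schemes [OM] and semisimple cosemisimple Hopf algebras [EG]. The quantizations of restricted Cartan type algebras in [Gr] and [HW] are obtained by twisting and remain in characteristic $p$. Our uniqueness theorem is a mixed characteristic counterpart of Drinfeld's formal one in [Dr].

The proof of non-existence has four steps. First, a pairing of $p$-th powers, modelled on the relation of Tate and Oort [TO], shows that a lift cannot remain a restricted enveloping algebra modulo $p$. Second, it can cease to be one only through an associator in $(\Lambda^3\mathfrak g)^{\mathfrak g}$ or a cobracket in $H^1(u(\mathfrak g),\Lambda^2\mathfrak g)$. Third, for the types $W,S,K$ these classes have positive degree, apart from the Witt exception. Fourth, a weight argument in the manner of Pinkham [Pi] turns any lift into a graded one, which cannot use classes of positive degree.

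## § 1 The classical objects

**1.1 Lifts.** Let $k$ be algebraically closed of characteristic $p\ge5$, with ring of Witt vectors $\mathbb W$. We write $\mathcal O$ for the ring of integers of a finite extension of $\mathbb W[1/p]$, and $\pi$ for a uniformizer.

Throughout, $\mathfrak g$ is a finite-dimensional restricted Lie algebra over $k$ which is simple as a Lie algebra. We put $A=u(\mathfrak g)$ and write $A^+$ for its augmentation ideal.

A *lift* of $A$ is a bialgebra, free over some $\mathcal O$, whose reduction modulo $\pi$ is $A$. It is automatically a Hopf algebra, since convolution invertibility can be tested modulo $\pi$. A *quasi-lift* is defined in the same way with a quasi-bialgebra (cf. [Dr]) whose associator $\Phi$ reduces to $1$.

We shall use the following standard fact (cf. [Li], §10.1).

**(1.1)** *If $Z$ is an integral scheme of finite type over $\mathcal O$ on which $p\neq0$, then every $k$-point of $Z$ is the reduction of a point over a finite extension of $\mathcal O$.*

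**1.2 Restricted simple Lie algebras.** For $p\ge7$, the algebra $\mathfrak g$ is classical or of Cartan type ([BW], [PS]). The classical algebras are $\mathfrak{sl}_m$ ($p\nmid m$), $\mathfrak{psl}_m$ ($p\mid m$), $\mathfrak{so}_m$, $\mathfrak{sp}_m$, and five exceptional ones of dimensions $14,52,78,133,248$.

Put $T(n)=k[x_1,\dots,x_n]/(x_i^p)$. The Cartan types are as follows (cf. [St]).

- $W(n)=\mathrm{Der}\,T(n)$. For $n=1$ it has the basis $e_i=x^{i+1}\partial$, $-1\le i\le p-2$, with $[e_i,e_j]=(j-i)e_{i+j}$.
- $S(n)$, $n\ge3$, is the derived algebra of the algebra of divergence-free fields. In the latter it has a complement spanned by the $n$ fields $\prod_{l\ne i}x_l^{p-1}\partial_i$.
- $H(2n)$ is the span of all monomials in $x_1,\dots,x_n,y_1,\dots,y_n$ except the top one, modulo constants, with the Poisson bracket $\{x_i,y_j\}=\delta_{ij}$.
- $K(2n+1)$ is the derived algebra of $T(2n+1)$, in variables $x_i,y_i,t$, with bracket
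$$[f,f']=\nabla(f)\,\partial_tf'-\nabla(f')\,\partial_tf+\{f,f'\},\qquad \nabla=2-\textstyle\sum_i(x_i\partial_{x_i}+y_i\partial_{y_i}).$$

In terms of the *rank* $r$, the maximal dimension of a torus, the dimensions are:

| algebra | $W(r)$ | $S(r+1)$, $r\ge2$ | $H(2r)$ | $K(2r-1)$, $r\ge2$ |
|---|---|---|---|---|
| dimension | $rp^r$ | $r(p^{r+1}-1)$ | $p^{2r}-2$ | $p^{2r-1}-\epsilon$ |

Here $\epsilon=1$ if $p\mid r+1$, in which case the top monomial is missing, and $\epsilon=0$ otherwise.

The algebras $W,S,K$ have standard gradings $\mathfrak g=\bigoplus_{j=-d}^{\tau}\mathfrak g_j$ with $\tau>2d$. Here $d=1$ for $W$ and $S$, and $d=2$ for $K$, where $t$ counts twice. The subalgebra $\mathfrak g_{\ge1}$ is generated by $\mathfrak g_1$, except in $W(1)$, where it is generated by $e_1,e_2$ (cf. [Vi] and [BGP], Ch. 2).

Every algebra on the list contains some $z\ne0$ with $z^{[p]}=0$: take a root vector or an element of top degree.

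**1.3 Cobar cohomology.** Let $H^j$ be the cohomology of the cobar complex $((A^+)^{\otimes j},\mathbf d)$ of the coalgebra $A$, with the adjoint action of $\mathfrak g$. Since $A^*$ is a truncated polynomial algebra, there are exact sequences of $\mathfrak g$-modules
$$0\to\Lambda^2\mathfrak g\to H^2\to\mathfrak g^{(1)}\to0,\qquad 0\to\Lambda^3\mathfrak g\to H^3\to\mathfrak g\otimes\mathfrak g^{(1)}\to0. \tag{1.2}$$
The exterior powers are represented by antisymmetric tensors, and $\mathfrak g$ acts trivially on the Frobenius twist $\mathfrak g^{(1)}$.

Recall also that a 1-cocycle of $A$ is the same as a Lie algebra 1-cocycle $c$ satisfying $c(z^{[p]})=z^{p-1}\cdot c(z)$.

For good filtrations we refer to [Ja-2], II.4. The class of modules having one is closed under tensor products and direct summands, and $\mathrm{Ext}^1$ from a Weyl module to such a module vanishes.

**Lemma 1.4.** *Let $G$ be simple and simply connected, with Lie algebra $\mathfrak s$. Let $N$ be a finite-dimensional $G$-module whose dominant weights $\lambda$ satisfy $\langle\lambda,\alpha^\vee\rangle\le b$ for all simple roots $\alpha$.*

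*(a) If $b\le p-3$ and $N$ has a good filtration, then $H^1(u(\mathfrak s),N)=0$.*

*(b) If $b<p$ and a finite-dimensional $G$-module $N'$ is generated over $\mathfrak s$ by vectors of dominant weights, then $\mathrm{Hom}_{\mathfrak s}(N',N)=\mathrm{Hom}_G(N',N)$.*

*Proof.* (a) By [Ja-1], §4, for a restricted dominant weight $\lambda$ one has $H^1(u(\mathfrak s),H^0(\lambda))=0$ unless $\lambda=p\omega_\alpha-\alpha$ for a simple root $\alpha$. In that case $\langle\lambda,\alpha^\vee\rangle=p-2$.

(b) The weights of the $G$-module $\mathrm{Hom}_{\mathfrak s}(N',N)$ are divisible by $p$. A non-zero map of dominant weight $p\nu$ is non-zero on some generator, of weight $\lambda$ say. Then $\lambda+p\nu$ is a dominant weight of $N$, so $\nu=0$. Hence $G$ acts trivially. $\square$

## § 2 The scheme of quasi-bialgebras

**2.1 Gauge transformations.** Fix a $\mathbb Z$-grading of $\mathfrak g$, possibly trivial. Choose a free graded $\mathbb W$-module $M=\mathbb W1\oplus M^+$ reducing to $A=k1\oplus A^+$.

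Let $E=\bigoplus_jE_j$ be the affine space of triples $(m,\Delta,\Phi)$ on $M$, graded by the degree of tensors. Let $Y\subset E$ be the affine $\mathbb W$-scheme of quasi-bialgebra structures with unit $1$ and counit the projection onto $\mathbb W1$. The grading defines an action of $\mathbb G_m$ on $Y$, and $A$ is a fixed point $y\in Y(k)$.

A *gauge transformation* of a point $x$ of $Y$ is a pair $(\sigma,F)$, with $\sigma\in GL(M^+)$ and $F\in1\otimes1+M^+\otimes M^+$ invertible for the multiplication of $x$. It acts by twisting with $F$ and then transporting by $\sigma$. These pairs form a smooth scheme $\Gamma_x$, open in an affine space. Let $\Omega\subset Y(k)$ be the image of $\Gamma_y$.

**Lemma 2.2.** *The orbit $\Omega$ is smooth and locally closed. All fibres of $\Gamma_y\to\Omega$ have dimension $\dim\Gamma_y-\dim\Omega$.*

*Proof.* A fixed $\gamma=(\sigma,F)\in\Gamma_y(k)$ acts on the open subset of $Y_k$ where $F$ is invertible. It maps this subset isomorphically onto a neighbourhood of $\gamma y$, and preserves gauge classes. So the constructible set $\Omega$ looks the same near each of its points, which gives the first claim. Composition with $\gamma$ identifies the fibres over $y$ and $\gamma y$, which gives the second. $\square$

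**2.3 The slice.** The tangent space $T_y\Omega$ is graded. Choose a graded direct summand $E'\subset E$ whose reduction is complementary to it, and a lift $\tilde y\in E_0$ of $y$. Put
$$X=Y\cap(\tilde y+E').$$
This is an affine $\mathbb G_m$-scheme over $\mathbb W$. By Lemma 2.2 and transversality,
$$y\ \text{ is an isolated point of }\ X_k\cap\overline\Omega. \tag{2.1}$$

**Lemma 2.4.** *After a finite extension of $\mathcal O$, every quasi-lift of $A$ is gauge equivalent to a point of $X(\mathcal O)$ reducing to $y$.*

*Proof.* View the quasi-lift as a point $x\in Y(\mathcal O)$. The condition $\gamma x\in\tilde y+E'$ is given by $\dim\Omega$ equations on $\Gamma_x$. At the identity of the special fibre, its zero scheme therefore has dimension at least $\dim\Gamma_y+1-\dim\Omega$. By (2.1) and Lemma 2.2, the special fibre of this zero scheme has dimension $\dim\Gamma_y-\dim\Omega$ there. So some component through the identity is not contained in the special fibre, and (1.1) applies. $\square$

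## § 3 Obstructions to lifting

**3.1 Standard deformations.** Let $R$ be $\mathcal O$, $k[[\pi]]$, or a quotient of one of these, and let $B\in Y(R)$ reduce to $y$. We call $B$ *standard modulo $\pi^n$* if $p\in\pi^nR$, $\Phi\equiv1 \bmod \pi^n$, and a homogeneous basis $(\bar z_i)$ of $\mathfrak g$ lifts to primitive elements $z_i$ of $B/\pi^n$.

In that case the ordered monomials in the $z_i$ with exponents less than $p$ form a basis of $B/\pi^n$. The primitive elements are then exactly the span $L$ of the $z_i$. Thus $L$ is a restricted Lie algebra and $B/\pi^n=u(L)$.

**Lemma 3.2.** *Let $B$ be standard modulo $\pi^n$, where $\pi^n\ne0$.*

*(a) After a twist congruent to $1$ modulo $\pi^n$, we have $\Phi\equiv1+\pi^n\phi \bmod \pi^{n+1}$ with $\phi\in(\Lambda^3\mathfrak g)^{\mathfrak g}$. The coproduct of $B/\pi^{n+1}$ is then coassociative.*

*(b) Suppose also that $\phi=0$ and $p\in\pi^{n+1}R$. Then $B$ determines a class in $H^1(A,\Lambda^2\mathfrak g)$. If this class vanishes, a further such twist makes $B$ standard modulo $\pi^{n+1}$.*

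*(c) Suppose that $B\in E_{\le0}$ and that each $z_i$ has degree $\le\deg\bar z_i$. Then $\phi$ and the class in (b) have degree $\le0$, and all choices can be made so as to preserve these two conditions.*

*Proof.* We work modulo $\pi^{n+1}$. Write $\Phi=1+\pi^n\phi$. For $z\in L$ choose a lift $a\in B$ of counit zero, and write
$$\Delta a=a\otimes1+1\otimes a+\pi^n\delta(z),\qquad\delta(z)\in A^+\otimes A^+.$$

(a) The pentagon identity gives $\mathbf d\phi=0$. Quasi-coassociativity gives $\mathbf d\delta(z)=\pm z\cdot\phi$, so the class of $\phi$ in $H^3$ is invariant. Since $\mathfrak g$ has no centre, (1.2) puts this class in $(\Lambda^3\mathfrak g)^{\mathfrak g}$.

Twisting by $1+\pi^nf$ changes $\phi$ by $\pm\mathbf df$. We may therefore take $\phi$ itself to be an invariant antisymmetric tensor. Then $\Phi$ commutes with the image of the iterated coproduct, so $\Delta$ is coassociative.

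(b) Now $\delta(z)$ is a 2-cocycle. Its class $c(z)\in H^2$ is independent of $a$ and depends only on the image of $z$ in $\mathfrak g$. Applying $\Delta$ to $[a,a']$ and to $a^p$, and using $p=0$, we get
$$c([z,z'])=z\cdot c(z')-z'\cdot c(z),\qquad c(z^{[p]})=z^{p-1}\cdot c(z).$$
As $\mathfrak g$ is perfect, the projection of $c$ to $\mathfrak g^{(1)}$ is zero. So $c$ is a cocycle with values in $\Lambda^2\mathfrak g$.

Suppose $c(z)=z\cdot f$ with $f\in\Lambda^2\mathfrak g$. The twist $1+\pi^nf$ keeps $\Phi=1$ and replaces $\delta(z)$ by $\delta(z)-z\cdot f$. The latter is a coboundary, so it can be removed by changing $a$.

(c) The tensors $\phi$ and $\delta(z_i)$ have degrees $\le0$ and $\le\deg\bar z_i$, provided the lifts of the $z_i$ are chosen of degree $\le\deg\bar z_i$. The complexes used above are graded, so a coboundary of degree $\le j$ is the coboundary of an element of degree $\le j$. $\square$

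**Lemma 3.3.** *No point $B\in Y(\mathcal O/p\pi)$ reducing to $y$ is standard modulo $p$.*

*Proof.* Suppose that $B$ is standard modulo $p$. By Lemma 3.2(a) we may assume that $B$ is a bialgebra with $B/p=u(L)$.

Choose $z\in B$ of counit zero, primitive modulo $p$, whose image $\bar z\in\mathfrak g$ is non-zero with $\bar z^{[p]}=0$. Choose $\xi\in B^*$ with $\langle1,\xi\rangle=0$ and $\langle z,\xi\rangle=1$. Then $z^p\in\pi B$. Also $\xi^p\in pB^*$, because $u(L)^*$ is a truncated polynomial algebra. Hence
$$\langle z^p,\xi^p\rangle=0. \tag{3.1}$$

We compute this pairing in a second way. Write the iterated coproduct of $z$ in $B^{\otimes p}$ as $Z+pw$. Here $Z=z_1+\dots+z_p$, with $z_i$ denoting $z$ in the $i$-th factor, and $w\in A^{\otimes p}$. Since $p\pi=0$,
$$(Z+pw)^p=Z^p+p\,(\mathrm{ad}\,Z)^{p-1}w .$$
The only monomial of $Z^p$ that pairs non-trivially with $\xi^{\otimes p}$ is $z_1\cdots z_p$. Thus $\langle Z^p,\xi^{\otimes p}\rangle=p!$.

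For $\xi_1,\dots,\xi_p$ in the augmentation ideal of $B^*$ we have
$$p\,\langle w,\xi_1\otimes\dots\otimes\xi_p\rangle=\langle z,\xi_1\cdots\xi_p\rangle .$$
The right side is symmetric in the $\xi_i$. Indeed a commutator $[\xi_i,\xi_{i+1}]$ lies in $pB^*$, there are $p-2\ge2$ other factors, and $\bar z$ kills the square of the augmentation ideal.

So the component $w^+$ of $w$ in $(A^+)^{\otimes p}$ is symmetric, and so is $w'=(\mathrm{ad}\,Z)^{p-2}w^+$. Then $\langle[Z,w'],\xi^{\otimes p}\rangle$ is a sum of $p$ equal elements of $k$, and vanishes. Consequently $\langle z^p,\xi^p\rangle=p!$, which is non-zero in $\mathcal O/p\pi$. This contradicts (3.1). $\square$

**Theorem 3.4.** *Let $\mathfrak g$ be one of the algebras of §1.2, with a $\mathbb Z$-grading such that:*

*(i) $(\Lambda^3\mathfrak g)^{\mathfrak g}$ and $H^1(A,\Lambda^2\mathfrak g)$ vanish in degrees $\le0$;*

*(ii) every restricted Lie algebra which is free over $k[[s]]$ and reduces to $\mathfrak g$ becomes isomorphic to $\mathfrak g$ over the algebraic closure of $k((s))$.*

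*Then $A$ has no quasi-lift.*

*Proof.* Suppose it has one. By Lemma 2.4, $X$ has an irreducible component through $y$ on which $p\ne0$. Its reduced coordinate ring is a finitely generated graded domain $C=\bigoplus_nC_n$, where the coordinates on $E_j$ have degree $-j$. Let $\mathfrak m\subset C_0$ be the maximal ideal defined by $y$.

*We claim that $C_n=0$ for all $n>0$.* Otherwise infinitely many $C_n$ with $n>0$ are non-zero. Each is a finitely generated torsion-free $C_0$-module, so $C_n\ne\mathfrak mC_n$ for these $n$. The finitely generated $k$-algebra $C_{\ge0}/\mathfrak mC_{\ge0}$ is therefore infinite-dimensional. It contains a non-nilpotent homogeneous element $f$ of positive degree, and $f$ remains non-nilpotent in $C/\mathfrak mC$.

Choose a $k$-point $x$ of $C/\mathfrak mC$ with $f(x)\ne0$. Let $f'$ be homogeneous of negative degree. Some product $f^a f'^{\,b}$ with $a,b>0$ has degree zero, and it vanishes at the fixed point $y$. It thus lies in $\mathfrak m$, so $f'(x)=0$. Hence $x=y+\sum_{j<0}x_j$ with $x_j\in E_j$, and $x\ne y$. It follows that
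$$x(s)=y+\sum_{j<0}s^{-j}x_j$$
is a non-constant curve in $X_k\cap E_{\le0}$.

By (i) and Lemma 3.2, a convergent product of twists turns $x(s)$ into some $u(L)$ over $k[[s]]$. By (ii), the generic point of the curve is then gauge equivalent to $y$ over an extension field. So the curve lies in $X_k\cap\overline\Omega$, contradicting (2.1). This proves the claim.

Now $C/C_{<0}=C_0$ is a domain in which $p\neq0$. By (1.1) there is a quasi-lift lying in $E_0$. By (i) and Lemma 3.2, a twist of it is standard modulo $p$. This contradicts Lemma 3.3. $\square$

## § 4 The classical and Hamiltonian types

**4.1 Small quantum groups.** Let $G$ be simple and simply connected, and let $\zeta$ be a primitive $p$-th root of 1. Lusztig's small quantum group has generators $E_i,F_i,K_i$, with $K_i^p=1$, and dimension $p^{\dim G}$. It has a Hopf form $\mathbf u_\zeta$ over $\mathbb Z[\zeta]$ whose reduction modulo $1-\zeta$ gives $u(\mathrm{Lie}\,G)$ (cf. [Lu-1], §6, and [Lu-2], §8).

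**Theorem 4.2.** *Let $p\ge7$, and assume that $\mathfrak g=\mathrm{Lie}(G)$ is simple. After a finite extension of $\mathcal O$, every quasi-lift of $u(\mathfrak g)$ is isomorphic to a twist of $\mathbf u_\zeta$, for some primitive $p$-th root of unity $\zeta$.*

*Proof.* Use the trivial grading. The module $\mathfrak g\cong\mathfrak g^*$ is a simple Weyl module, so $\Lambda^2\mathfrak g$ has a good filtration. Its dominant weights satisfy $\langle\lambda,\alpha^\vee\rangle\le4$. Outside type $G_2$ this holds because roots pair with coroots to at most $2$. In type $G_2$ the dominant weights are $3\omega_1,\ \omega_1+\omega_2,\ 2\omega_1,\ \omega_2,\ \omega_1,\ 0$.

Lemma 1.4 gives
$$H^1(A,\Lambda^2\mathfrak g)=0,\qquad(\Lambda^3\mathfrak g)^{\mathfrak g}\subset\mathrm{Hom}_G(\mathfrak g,\Lambda^2\mathfrak g).$$
The dimension of the last space is a good filtration multiplicity. It is therefore $1$, as in characteristic zero.

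Consider a tangent vector to $Y_k$ at $y$ whose associator class in $(\Lambda^3\mathfrak g)^{\mathfrak g}$ is zero. By Lemma 3.2 it is a twist of $u(L)$, for a first order deformation $L$ of $\mathfrak g$. Since $H^2(\mathfrak g,\mathfrak g)=0$ by [Ru], $L$ is trivial as a Lie algebra. It is then trivial as a restricted Lie algebra, because it has no centre. So the vector lies in $T_y\Omega$. Therefore $\dim T_yX_k\le1$, and the completed local ring of $X$ at $y$ has the form
$$\widehat C=\mathbb W[[v]]/I .$$

By Lemma 3.3 there is no $\mathbb W$-algebra map $\widehat C\to\mathbb W/p^2$. So $I$ contains a series $f$ with $f(0)\in p\,\mathbb W^\times$. Then $\mathbb W[[v]]/(f)$ is regular of dimension one, that is, a discrete valuation ring.

By Lemma 2.4, $\mathbf u_\zeta$ gives a map from $\widehat C$ to some $\mathcal O$. Hence $\widehat C$ is not Artinian. It follows that $\widehat C=\mathbb W[[v]]/(f)$ and that this map is injective. Thus $\widehat C$ is a domain, finite over $\mathbb W$.

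All embeddings of $\widehat C$ into the algebraic closure of $\mathbb W[1/p]$ are Galois conjugate. By Lemma 2.4, every quasi-lift is therefore gauge equivalent to a Galois conjugate of $\mathbf u_\zeta$. Such a conjugate is $\mathbf u_{\zeta'}$ for another primitive $p$-th root $\zeta'$. $\square$

The next proof uses the familiar Moyal deformation of the Poisson bracket (cf. [Vi], part II, for its infinitesimal version).

**Theorem 4.3.** *If $p\ge5$ and $\mathfrak g$ is classical or Hamiltonian, then $u(\mathfrak g)$ has a lift.*

*Proof.* By §4.1, the only classical case left is $\mathfrak{psl}_m$ with $p\mid m$. In $\mathbf u_\zeta$ for $SL_m$, the grouplike element $\kappa=K_1K_2^2\cdots K_{m-1}^{m-1}$ is then central of order $p$. Over the fraction field of $\mathbb W[\zeta]$, the quotient by $\kappa-1$ has dimension $p^{m^2-2}$. The image of $\mathbf u_\zeta$ spans a Hopf order in it. The reduction of this order is a Hopf quotient of $u(\mathfrak{sl}_m)$, hence equals $u(\mathfrak{sl}_m/J)$ for a one-dimensional ideal $J$. That ideal is the centre.

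By (1.1), a bialgebra lifts exactly when it lies in the closure of the generic fibre of the scheme of bialgebra structures. So liftability is a closed condition. It now suffices to degenerate $\mathfrak{psl}_{p^n}$ to $H(2n)$ through restricted Lie algebras.

Consider the Weyl algebra over $k[s]$ with $[x_i,y_j]=s\delta_{ij}$, modulo $x_i^p=y_i^p=0$. It is free on the monomials $x^ay^b$ with exponents less than $p$. For $s\ne0$ it is $\mathrm{End}\,T(n)$, via $y_i=-s\partial_i$, and only the top monomial has non-zero trace.

Let $L$ be the span of the other monomials, modulo constants, with bracket $s^{-1}[\ ,\ ]$. Its fibre is $\mathfrak{psl}_{p^n}$ for $s\neq0$ and $H(2n)$ for $s=0$. No fibre has a centre, so $\mathrm{ad}\,L$ is a direct summand of $\mathrm{End}\,L$. It is closed under $p$-th powers generically, hence over $k[s]$. Thus $L$ is restricted. $\square$

## § 5 The quantum Witt algebras

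**5.1 Construction.** Let $(p,j)$ be $(5,3)$ or $(7,4)$. Let $q$ be a primitive $p$-th root of 1, let $\mathcal O=\mathbb W[q]$, and let $\mathbb K$ be its fraction field. Put $(m)_q=1+q+\dots+q^{m-1}$. On $\mathcal T=\mathcal O[t]/(t^p)$ define
$$g(t^m)=q^mt^m,\qquad x(t^m)=(m)_q\,t^{m-1},\qquad y(t^m)=(m)_q\,t^{m+j}.$$
Thus $x$ is Jackson's $q$-derivative.

These operators make $\mathcal T_{\mathbb K}$ a module algebra over the Hopf algebra with generators $g,x,y$, relations
$$g^p=1,\qquad gx=q^{-1}xg,\qquad gy=q^jyg,$$
and coproduct
$$\Delta g=g\otimes g,\qquad\Delta x=x\otimes1+g\otimes x,\qquad\Delta y=y\otimes1+g\otimes y .$$
Let $\mathbf H$ be its quotient by the annihilator of all tensor powers of $\mathcal T_{\mathbb K}$. This is a Hopf algebra, graded by $\deg g=0$, $\deg x=-1$, $\deg y=j$.

A skew-primitive element that kills $t$ kills $\mathcal T_{\mathbb K}$, and hence all its tensor powers. Therefore:

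**(5.1)** *If $r\in\mathbf H$ satisfies $\Delta r=r\otimes1+g^n\otimes r$ and $r(t)=0$, then $r=0$.*

**Proposition 5.2.** $\dim\mathbf H=p^p$.

*Proof.* Filter $\mathbf H$ by *length* in $x,y$. Then $\mathrm{gr}\,\mathbf H=\mathbf B\,\#\,\mathbb K\langle g\rangle$, where $\mathbf B$ is a braided Hopf algebra generated by $x,y$. It maps onto the Nichols algebra $\mathfrak B$ of their span.

With $Q=q^{-1}$, the braiding satisfies
$$q_{11}=Q,\qquad q_{22}=Q^{\,j-1},\qquad q_{12}q_{21}=Q^{-(j-1)},$$
because $2j-1=p$. It is thus of Cartan type $B_2$ for $p=5$ and $G_2$ for $p=7$. In both cases there are $p-1$ positive roots.

By [AS], Theorem 5.1, $\mathfrak B$ has dimension $p^{p-1}$. It is defined by the two quantum Serre relations and the $p$-th powers of the root vectors $x_\beta$. The root vectors have the distinct degrees $-1,1,2,\dots,p-2$. So the relations have the following invariants.

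| relation | length mod $p$ | degree |
|---|---|---|
| $(\mathrm{ad}\,x)^j\,y$ | $j+1$ | $0$ |
| $(\mathrm{ad}\,y)^2\,x$ | $3$ | $p$ |
| $x_\beta^{\,p}$ | $0$ | $p\deg x_\beta$ |

No two relations have the same pair of invariants.

Suppose that $\mathbf B\to\mathfrak B$ is not injective, and let $n\geq 2$ be the least length occurring in its kernel. Then one of the listed relations, of length $n$ and degree $D$ say, gives a non-zero primitive element $\bar r$ of $\mathbf B$. Lift it to $r\in\mathbf H$ of degree $D$ and length $\le n$. The element
$$\omega=\Delta r-r\otimes1-g^n\otimes r$$
has length less than $n$. It is a 2-cocycle of the coalgebra $\mathbf H$, with coefficients in the one-dimensional comodules given by $g^n$ and $1$.

If $\omega\ne0$, its leading term is such a cocycle for $\mathrm{gr}\,\mathbf H$, of some length $m<n$. The corresponding cohomology is the part of the cobar cohomology of $\mathbf B$ in lengths congruent to $n$ modulo $p$. In length $m$ we may replace $\mathbf B$ by $\mathfrak B$.

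The second cobar cohomology of $\mathfrak B$ is dual to the space of minimal relations of its graded dual, which is a Nichols algebra of the same Cartan type. A non-zero class would thus require a listed relation of length $m\equiv n$ and degree $D$. By the table this is the relation $\bar r$ itself, which is impossible since $m<n$.

So the leading term is a coboundary, and we can lower $m$ by correcting $r$. After finitely many steps $\omega=0$.

If $D\ne0$, then $|D|\ge p$, so $r(t)=0$. If $D=0$, then $n=j+1$, and $r-\lambda(g^n-1)$ kills $t$ for a suitable $\lambda\in\mathbb K$. In both cases (5.1) gives $r\in\mathbb K\langle g\rangle$, contradicting $\bar r\ne0$. Hence $\mathbf B=\mathfrak B$. $\square$

**Theorem 5.3.** *For $p=5,7$, the $\mathcal O$-subalgebra $\mathbf H_{\mathcal O}\subset\mathbf H$ generated by $x$, $y$ and $h=(g-1)/(q-1)$ is a lift of $u(W(1))$.*

*Proof.* We have $\Delta h=h\otimes1+g\otimes h$ and $h(t^m)=(m)_qt^m$. So $\mathbf H_{\mathcal O}$ is a bialgebra preserving each lattice $\mathcal T^{\otimes n}$. By Proposition 5.2, $\mathbf H$ acts faithfully on a finite sum of tensor powers. Hence $\mathbf H_{\mathcal O}$ is free of rank $p^p$.

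Modulo $\pi=q-1$ we have $g=1$. The generators $x,h,y$ become primitive and act on $k[t]/(t^p)$ as $e_{-1},e_0,e_j$, which generate $W(1)$.

The algebra $u(W(1))$ acts faithfully on the sum of the tensor powers of $k[t]/(t^p)$, since a non-zero Hopf ideal contains a non-zero primitive element. We obtain a surjection of bialgebras $\mathbf H_{\mathcal O}/\pi\to u(W(1))$. Both sides have dimension $p^p$. $\square$

## § 6 The types W, S and K

From now on $p\ge7$. We verify the two hypotheses of Theorem 3.4.

Extensions between restricted simple modules for the Cartan types are studied in general in [Ma]. We need one graded vanishing statement and prove it directly. The reduction to $\mathfrak g_{\ge0}$ is the usual one (cf. [Vi]).

**Proposition 6.1.** *Let $\mathfrak g$ be of type $W$, $S$ or $K$, other than $W(1)$ with $p=7$. Then $(\Lambda^3\mathfrak g)^{\mathfrak g}$ and $H^1(A,\mathfrak g\otimes\mathfrak g)$ vanish in degrees $\le0$.*

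*Proof.* The module $\mathfrak g^*$ is simple, with lowest degree $-\tau<-2d$. A non-zero homomorphism from it is injective. Hence
$$(N\otimes\mathfrak g)^{\mathfrak g}_{\le0}=0\quad\text{for every graded module $N$ concentrated in degrees $\ge-2d$.} \tag{6.1}$$
Taking $N=\mathfrak g\otimes\mathfrak g$ proves the first assertion.

*Reduction to $\mathfrak g_{\ge0}$.* Put $\mathfrak p=\mathfrak g_{\ge0}$ and $U=\mathfrak g/\mathfrak g_{>-d}$. The projection $\mathfrak g\to U$ embeds $\mathfrak g$ in the coinduced module $I=\mathrm{Hom}_{u(\mathfrak p)}(A,U)$, which is concentrated in degrees $\ge-d$. By (6.1) for $N=I/\mathfrak g$ and Shapiro's lemma,
$$H^1(A,\mathfrak g\otimes\mathfrak g)_{\le0}\hookrightarrow H^1(A,I\otimes\mathfrak g)_{\le0}=H^1(u(\mathfrak p),U\otimes\mathfrak g)_{\le0}.$$

Let $\hat{\mathfrak g}=W(n)$ if $\mathfrak g=S(n)$, and $\hat{\mathfrak g}=\mathfrak g$ otherwise. The last group embeds in $H^1(u(\mathfrak p),U\otimes\hat{\mathfrak g})$, provided $U\otimes(W(n)/S(n))$ has no $\mathfrak p$-invariants in degrees $\le0$.

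To check this, identify $W(n)_i/S(n)_i$ with $T(n)_i$ for $i=0,1,2$ by the divergence. The space $U\otimes1$ has no $\mathfrak{sl}_n$-invariants. No non-zero element of $U\otimes T(n)_1$ is killed by all the fields $x_l^2\partial_i$ with $l\ne i$.

So let $c:\mathfrak p\to U\otimes\hat{\mathfrak g}$ be a cocycle of degree $\delta\le0$. We show that it is a coboundary. By §1.2 it suffices to make it vanish on $\mathfrak g_0$ and $\mathfrak g_1$, and also on $e_2$ in the case of $W(1)$.

*Normalization on $\mathfrak g_0$.* For $W$ and $K$ the grading derivation is the adjoint action of an element of $\mathfrak g_0$, so we may assume $p\mid\delta$. If $\delta\le-p$, then $c$ kills $\mathfrak g_0,\mathfrak g_1,\mathfrak g_2$, because $2-p<-2d$. So for these two types we may assume $\delta=0$.

Let $G_0$ be $SL_n$ for $W(n)$ and $S(n)$, and $Sp_{2n}$ for $K(2n+1)$. Let $V$ be its natural module. The quotient $\mathfrak g_0/\mathrm{Lie}(G_0)$ is a torus. The cocycle maps $\mathfrak g_0$ into
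$$V\otimes V\otimes S^{\delta+2}V^*\quad(\text{types }W,S),\qquad S^4V\oplus S^2V\oplus k\quad(\text{type }K).$$
These modules satisfy Lemma 1.4(a) with $b=4$. Since a torus has no higher restricted cohomology, we may assume $c(\mathfrak g_0)=0$.

Then $c$ is $\mathfrak g_0$-equivariant. For $\xi\in U^*$, the map $D=D_\xi=(\xi\otimes1)c$ is a derivation $\mathfrak g_{\ge1}\to\hat{\mathfrak g}$.

*The case $W(1)$, $p\ge11$.* Subtracting a multiple of the coboundary of $e_{-1}\otimes e_1$, we may assume $De_1=ae_2$ and $De_2=0$. From $e_3=[e_1,e_2]$ and $e_5=[e_2,e_3]$ we get $De_3=De_5=0$. From $2e_4=[e_1,e_3]$ we get $2De_4=ae_5$. Then $3e_5=[e_1,e_4]$ gives
$$4a\,e_6=0. \tag{6.2}$$
Since $p\ge11$, we have $e_6\ne0$, so $a=0$.

*The case $K(2n+1)$.* As modules over $\mathfrak{sp}_{2n}$,
$$\mathfrak g_1=S^3V\oplus tV,\qquad\mathfrak g_3=S^5V\oplus tS^3V\oplus t^2V .$$
The modules $S^iV$ with $i<p$ are simple and pairwise non-isomorphic. So $Df=a\,tf$ for $f\in S^3V$, and $D(tv)=b\,t^2v$ for $v\in V$.

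We have $[t^2,f]=2tf$ and $[t^2,tv]=0$. Subtracting a multiple of the coboundary of $1\otimes t^2$, we may assume $a=0$. Now apply $D$ to
$$3\,[tx_1,x_1^3]=3x_1^4=[x_1^3,x_1^2y_1].$$
This gives $6b\,tx_1^4=0$, so $b=0$.

*The cases $W(n)$, $n\ge2$, and $S(n)$.* Here $V=U$ is spanned by the $\partial_i$, and $c$ maps $\mathfrak g_1$ into $N=V\otimes V\otimes S^{\delta+3}V^*$. We may assume $\delta\ge-3$.

The divergence-free part of $W(n)_1$ is generated over $\mathfrak{sl}_n$ by any one field $x_i^2\partial_l$ with $i\ne l$, in particular by its highest weight vector. The quotient of $W(n)_1$ by it is $V^*$. So Lemma 1.4(b) applies with $b=5$, and $c|_{\mathfrak g_1}$ is $SL_n$-equivariant.

Suppose $\mathfrak g=S(n)$ and $c(\mathfrak g_1)\neq0$. The centre of $SL_n$ forces $n\mid\delta$. The case $n=3$, $\delta=-3$ is impossible, as the weight of $x_1^2\partial_2$ does not occur in $V\otimes V$. So again $\delta=0$. Moreover $c|_{\mathfrak g_1}$ extends equivariantly to $W(n)_1$, since $\mathrm{Ext}^1_{SL_n}(V^*,N)=0$.

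In both cases we thus have a $GL_n$-equivariant map $W(n)_1\to N$. By the first fundamental theorem of invariant theory [DP], it is a combination of contractions. With $\theta=\sum_i x_i\partial_i$ and $\xi$ a linear function, this means
$$D_\xi f=a\,\xi f+b\,\xi\,(\mathrm{div}f)\,\theta+a'f(\xi)\,\theta .$$
The coboundary of $\sum_i\partial_i\otimes x_i\theta$ gives $f(\xi)\theta-\xi f$, so we may assume $a'=0$.

For $S(n)$ the term with $b$ is absent. Applying $D_{x_2}$ to $[x_1^2\partial_2,x_1^2\partial_3]=0$ gives $a\,x_1^4\partial_3=0$, so $a=0$.

For $W(n)$, applying $D_{x_1}$ to $[x_1^2\partial_1,x_2^2\partial_2]=0$ gives
$$(a+4b)\,x_1^2x_2^2\partial_2+2b\sum_{i\ge3}x_1^2x_2x_i\partial_i=0 .$$
This settles $n\ge3$, and gives $a+4b=0$ for $n=2$.

For $n=2$, put $f=x_1^2\partial_2$ and $f'=[x_1^2\partial_1,f]=2x_1^3\partial_2$. With $D=D_{x_2}$ we find
$$Df=a\,x_1^2x_2\partial_2,\qquad Df'=4a\,x_1^3x_2\partial_2-(a+2b)\,x_1^4\partial_1 .$$
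Applying $D$ to $[f,f']=0$ gives $4(a+b)\,x_1^5\partial_2=0$. Hence $a=b=0$. $\square$

**Proposition 6.2.** *Every $\mathfrak g$ of type $W$, $S$ or $K$ satisfies condition (ii) of Theorem 3.4.*

*Proof.* Let $L$ be a deformation as in (ii), and let $L'$ be its geometric generic fibre. Saturation and reduction turn ideals and restricted subalgebras of $L'$ into ideals and restricted subalgebras of $\mathfrak g$ of the same dimension. In particular $L'$ is simple, so it is on the list of §1.2.

The rank $r'$ of $L'$ is at least the rank $r$ of $\mathfrak g$. Indeed, choose an element generating an $r$-dimensional torus of $\mathfrak g$ under the $p$-map, and lift it to $L$. Any $r$ consecutive iterated $p$-th powers of the lift are linearly independent. Sufficiently high ones are semisimple, and they commute.

Every toral element $h=h^{[p]}$ of $\mathfrak g$ lifts to a toral element of $L$, namely the $s$-adic limit of the iterated $p$-th powers of any lift. The multiplicities $m_a$ of the eigenvalues $a\in\mathbb F_p$ of $\mathrm{ad}\,h$ are the same on $\mathfrak g$ and on $L'$. Put
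$$\chi(h)=\sum_{a}m_a\,e^{2\pi ia/p}\in\mathbb C .$$

*Suppose that $L'$ is of Cartan type.* By the table in §1.2, algebras of different types and equal rank have different dimensions, $W$ being the smallest. Also $\dim S(r+1)<\dim W(r+1)$. Since $r'\ge r$, this gives $L'\cong\mathfrak g$ when $\mathfrak g$ is of type $W$ or $S$.

Let $\mathfrak g=K(2r-1)$. The algebras $H(2r')$ with $r'\geq r$ and $K(2r'-1)$ with $r'>r$ are too large.

Type $S$ would require $r'(p^{r'+1}-1)=p^{2r-1}-\epsilon$. This is impossible for $\epsilon=0$, as the left side is not a power of $p$. For $\epsilon=1$, the quotient $r'\ge2$ would have the form $1+p^{r'+1}+\cdots$, which exceeds $r'$.

If $L'=W(r')$, then $\mathfrak g$ has a restricted subalgebra $\mathfrak h$ of codimension $r'$. Its action on $\mathrm{Hom}_{u(\mathfrak h)}(A,k)\cong T(r')$ embeds $\mathfrak g$ in $W(r')$. Equality of dimensions gives $\mathfrak g\cong W(r')$, which is false. Hence $L'\cong\mathfrak g$.

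*Suppose that $L'$ is classical.* The five exceptional dimensions do not occur for $W,S,K$. We distinguish two cases.

First let $\mathfrak g$ be $W(n)$, or $K(n)$ with $\epsilon=0$. Then $\dim\mathfrak g=\ell p^n$ with $\ell\le n$. The dimension of $\mathfrak{psl}_m$ is prime to $p$. If $p^n$ divides $m^2-1$ or $m(m\pm1)/2$, the quotient is at least $(p^n-1)/2>n$. This is a contradiction.

Next let $\mathfrak g$ be $S(n)$, or $K(n)$ with $\epsilon=1$. We find a toral $h$ and an integer $c\ge1$ such that $\chi(jh)=-c$ for all $j\in\mathbb F_p^\times$.

- For $K(n)$ take $h=t$. All eigenvalues are equally frequent on $T(n)$, and the missing monomial has eigenvalue $0$. So $c=1$.
- For $S(n)$ take $h=x_1\partial_1-x_2\partial_2$. All eigenvalues are equally frequent on $W(n)$ and on $T(n)$. The cokernel of the divergence is one-dimensional. It has eigenvalue $0$, as do the $n$ complementary fields of §1.2. So $c=n-1$.

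Represent the lift of $h$ by a toral $m\times m$ matrix, subtracting a scalar if $L'=\mathfrak{psl}_m$. Let $a_j=\sum_\lambda e^{2\pi ij\lambda/p}$, summed over its eigenvalues $\lambda$.

For $\mathfrak{so}_m$ and $\mathfrak{sp}_m$ the $a_j$ are real, and $(a_j^2\mp a_{2j})/2=-c$. Hence $|a_{2j}|=a_j^2+2c>|a_j|$ for every $j\ne0$. This fails when $|a_j|$ is maximal.

For $\mathfrak{sl}_m$ we get $|a_1|^2-1=-c$. So $c=1$, and the dimensions give $m^2=p^n$ with $n$ odd, which is impossible.

For $\mathfrak{psl}_m$ we get $|a_1|^2-2=-c$, so $c\le2$. The dimensions give $m^2=p^n+1$ or $m^2=2p^3$. The first contradicts $p\mid m$, and the second is not a square. $\square$

**Theorem 6.3.** *Let $\mathfrak g$ be a restricted simple Lie algebra over an algebraically closed field of characteristic $p\ge7$. The following are equivalent:*

*(a) $u(\mathfrak g)$ lifts to a Hopf algebra in characteristic zero;*

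*(b) $u(\mathfrak g)$ lifts to a quasi-bialgebra in characteristic zero;*

*(c) $\mathfrak g$ is classical, or Hamiltonian, or $p=7$ and $\mathfrak g=W(1)$.*

*Proof.* Clearly (a) implies (b). Theorems 4.3 and 5.3 show that (c) implies (a). If (c) fails, then Propositions 6.1 and 6.2 apply to $\mathfrak g$. As $\Lambda^2\mathfrak g$ is a direct summand of $\mathfrak g\otimes\mathfrak g$, Theorem 3.4 shows that (b) fails. $\square$

*Remark.* For $p=5$ we have shown that the classical algebras, the Hamiltonian algebras and $W(1)$ lift, but we do not claim that this list is complete. Both propositions above use $p\ge7$. For instance, $S(3)$ has the dimension of $E_8$ when $p=5$. The Melikyan algebra would also have to be considered.

## Appendix: the case $\mathfrak g=W(1)$

By Theorems 5.3 and 6.3, for $p\ge5$ the Witt algebra has a quantum lift exactly when $p=5$ or $p=7$. These are the primes for which $e_6=0$, so that (6.2) imposes no condition.

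For these primes the lift $\mathbf H_{\mathcal O}$ quantizes a Poisson structure on the finite group scheme attached to $W(1)$. Reducing $(\Delta-\Delta^{op})/(q-1)$ modulo $q-1$ gives the cobracket
$$\delta(e_0)=0,\qquad\delta(e_{-1})=e_0\wedge e_{-1},\qquad\delta(e_j)=e_0\wedge e_j .$$

The proof of Proposition 5.2 shows that the Serre relations of $\mathbf H$ take the form
$$(\mathrm{ad}\,x)^j\,y=\lambda\,(g^{j+1}-1),\qquad(\mathrm{ad}\,y)^2\,x=0 .$$
Here $\lambda\ne0$, because the first relation reduces to $(\mathrm{ad}\,e_{-1})^je_j=(j+1)!\,e_0$.
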